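\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,stmaryrd}
\usepackage[margin=30mm]{geometry}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\bF{\mathbb{F}}
\newcommand\bG{\mathbb{G}}
\newcommand\m{\mathfrak{m}}
\newcommand\g{\mathfrak{g}}
\newcommand\sD{\mathscr{D}}
\newcommand\sM{\mathscr{M}}
\newcommand\sN{\mathscr{N}}
\newcommand\sO{\mathscr{O}}
\newcommand\cH{\mathcal{H}}
\newcommand\cR{\mathcal{R}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\hD{\widehat{D}}
\newcommand\pd{\partial}
\newcommand\ten{\otimes}
\newcommand\llb{\llbracket}
\newcommand\rrb{\rrbracket}
\newcommand\fr{\square}
\newcommand\oR{\mathbf{R}}
\newcommand\oL{\mathbf{L}}
\DeclareMathOperator\Spf{Spf}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Crys{Crys}
\DeclareMathOperator\Nil{Nil}
\DeclareMathOperator\Op{Op}
\DeclareMathOperator\AH{AH}

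\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On quantum groups via $q$-de Rham cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a flag variety, the canonical $q$-deformation of $D$-modules supplied by $q$-de Rham cohomology is the Drinfeld--Jimbo deformation. For $p$ greater than the Coxeter number, coherent torsion $q$-crystals (or prismatic crystals) on the ordinary flag variety are derived equivalent to nilpotent modules with trivial central character for the quantum group over $\Z_p\llb q-1\rrb$. On the group itself, $q$-crystals are nilpotent modules over the Heisenberg double. Both results come from a rigidity theorem, proved using $\Lambda_p$-rings, which recognises $q$-crystals from a single dense chart.
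\end{abstract}

\maketitle

\section*{Introduction}

Jackson's $q$-derivative deforms the Weyl algebra to the algebra with relation $\nabla x-qx\nabla=1$, whose modules are $q$-connections. Scholze conjectured in \cite{Sch} that after $(q-1)$-adic completion, this deformation does not depend on co-ordinates. Pridham \cite{Pri} reduced the dependence to a $\Lambda$-ring structure, and the $q$-crystalline site of Bhatt and Scholze \cite[\S 16]{BS} removes it over $\Z_p\llb q-1\rrb$. Crystals on that site are described locally by quasi-nilpotent $q$-connections, and agree with prismatic crystals \cite{Cha,GLQ,Li,MT}. Every smooth scheme over $\Z_p$ thus has a canonical $q$-deformation of its nilpotent $D$-modules. On a flag variety, $D$-modules are derived equivalent to representations of a Lie algebra $\g$ \cite{BMR}, and these have another $q$-deformation, given by the quantum group $U_q(\g)$. A resemblance between the two theories at roots of unity was already noted in \cite[\S 3]{Sch}.

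We show that the two deformations are the same. Let $G$ be a split, simply connected, almost simple group, and let $p$ exceed its Coxeter number. Then the bounded derived category of coherent torsion $q$-crystals on the flag variety is equivalent to that of nilpotent $U_q(\g)$-modules with trivial central character. On $G$ itself, such crystals are the nilpotent modules over the Heisenberg double $O_q(G)\# U_q(\g)$ (Theorem \ref{mainthm}). The completed central quotient of $U_q(\g)$ is therefore a ring of global $q$-difference operators on the classical flag variety, and can be constructed with no reference to the quantum Serre relations. It also inherits symmetries which those relations conceal: every element of $G(\Z_p)$ lifts to an automorphism of it, as does every substitution $q\mapsto q^a$ with $a\in\Z_p^{\times}$ (Corollary \ref{symcor}).

Localisation theorems for quantum groups have been proved by Lunts and Rosenberg \cite{LR}, Tanisaki \cite{Tan1,Tan2}, Backelin and Kremnizer \cite{BKr}, and in a $p$-adic analytic setting by Dupr\'e \cite{Dup}. In each of them, the geometric category is built from the quantum group. Ours is defined in the same way for all smooth schemes. For $\mathrm{SL}_2$, the link is visible in the $q$-oscillator formulae of \cite{Hay}, because $\mathbb{P}^1$ is toric. In higher rank the quantum flag variety is non-commutative, while $q$-crystals live on commutative rings. Over $\Q\llb q-1\rrb$ both deformations become trivial, so the content of the comparison is integral (Remark \ref{nontrivrmk}).

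The main step is a rigidity theorem (Theorems \ref{rigidthm} and \ref{recogthm}). Under a vanishing condition satisfied by affine schemes and flag varieties, a deformation of the sheaf of differential operators which is given by $q$-derivatives on \emph{one} dense chart is given by $q$-derivatives on \emph{every} chart, and its modules are $q$-crystals. Obstructions to comparing two deformations can be detected on a dense chart. There they vanish, because every infinitesimal automorphism can be integrated using a $\Lambda_p$-ring structure on symbols. For quantum groups, the dense chart is a quantum torus.

The equivalences depend on choices, and we work one prime at a time. Remark \ref{finalrmk} describes what is left open.

\tableofcontents

\section{Rigidity for $q$-difference operators}

Fix a prime $p$, and write $t:=q-1$, $A:=\Z_p\llb t\rrb$, $\m:=(p,t)$ and $[n]_q:=(q^n-1)/t$. We let $X$ be a smooth, separated, quasi-compact $p$-adic formal scheme over $\Z_p$, with special fibre $X_0$. Sheaves are taken in the Zariski topology.

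A \emph{chart} is an affine open $V=\Spf R\subset X$ with \'etale co-ordinates $\fr=(x_1,\ldots,x_d)$. We write $\pd_i:=\pd/\pd x_i$ and use multi-index notation; the operators $\pd^{[k]}:=\pd^k/k!$ preserve $R$. As in \cite{Pri}, a chart makes $R$ a $\Lambda_p$-ring, with the Frobenius lift $\Psi^p$ for which the $x_i$ have rank $1$, meaning $\Psi^p(x_i)=x_i^p$. Its iterates are written $\Psi^{p^k}$.

\subsection{Deformations of differential operators}

\begin{lemma}\label{powerlemma}
Let $C$ be an $A$-algebra, and let $z\in C$ be central modulo $\m$. Let $\delta\colon C\to C$ be $A$-linear, with $\delta(ab)=\delta(a)\sigma(b)+\tau(a)\delta(b)$ for $A$-algebra automorphisms $\sigma,\tau$ which are the identity modulo $\m$. Then $\delta(z^{p^k})\in\m^kC$. In particular, $z^{p^k}$ is central modulo $\m^k$.
\end{lemma}
\begin{proof}
If $w$ is central modulo $\m$ and $\delta(w)\in\m^jC$, then
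\[
\delta(w^p)=\sum_i\tau(w)^i\delta(w)\sigma(w)^{p-1-i}\equiv pw^{p-1}\delta(w)\equiv0\mod\m^{j+1}.
\]
Now use induction. For the last statement, take $\delta$ to be an inner derivation.
\end{proof}

Write $D_0$ for the sheaf of crystalline differential operators on $X_0$. The $p$-curvature identifies its centre with $\Sym T_{X_0}$, by $f\mapsto f^p$ and $\pd_i\mapsto\pd_i^p$ \cite[\S 1]{BMR}. Let $\hD$ be the $\sO_X$-linear dual of the completed divided power envelope of the diagonal. On a chart,
\[
\hD(V)=\prod_{n\in\mathbb{N}_0^d}R\,\pd^n,
\]
and $\hD/p$ is the completion of $D_0$ along the zero section of $T^*X_0$. Evaluating on the monomials $x^n$ shows that $\hD$ acts faithfully on $\sO_X$.

\begin{definition}
A \emph{deformation} on $X$ is a sheaf $\sD$ of $A$-algebras with a $\sD$-module $\sM$, both $t$-torsion-free and $t$-adically complete, and an identification $(\sD/t,\sM/t)=(\hD,\sO_X)$. We usually denote it just by $\sD$. An isomorphism of deformations, or of their reductions modulo $t^n$, is an $A$-linear isomorphism of pairs which is the identity modulo $t$.

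We write $I\subset\sD$ for the preimage of the ideal of $\hD/p$ generated by the $p$-curvatures.
\end{definition}

Since $\hD$ and $\sO_X$ have no higher cohomology on charts, taking sections over a chart $V$ commutes with reduction modulo $t^n$. The ring $\sD(V)$ is Noetherian and $I$-adically complete, because $\hD(V)/p$ is so.

Faithfulness of the action of $\hD$ shows that a section of $\sD$ which kills $\sM/t$ is divisible by $t$. Thus $\sD$ acts faithfully on $\sM$, and it is \emph{saturated}: an endomorphism $u$ of $\sM$ lies in $\sD$ whenever $tu$ does.

\begin{definition}
On a chart, let $\gamma_i$ be the $A$-algebra automorphism of $\sO_V\llb t\rrb$ which is the identity modulo $t$ and sends $x_j$ to $q^{\delta_{ij}}x_j$. Set $\nabla_i:=(tx_i)^{-1}(\gamma_i-1)$. The \emph{standard deformation} is
\[
\sD_{\fr}:=\prod_n\sO_V\llb t\rrb\,\nabla^n,\qquad\sM_{\fr}:=\sO_V\llb t\rrb,
\]
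where the $\nabla_i$ commute and $\nabla_if=\gamma_i(f)\nabla_i+\nabla_i(f)$. A deformation on $X$ is \emph{standard on $V$} if its restriction to $V$ is isomorphic to $\sD_{\fr}$.
\end{definition}

Multiplication of these infinite sums is well defined by Lemma \ref{powerlemma}, applied to the elements $\nabla_i^p$. They act on $\sM_{\fr}$ because $\nabla_i^p\sM_{\fr}\subset\m\sM_{\fr}$. Note that $\gamma_i^c=\sum_k\binom ck(tx_i\nabla_i)^k$ lies in $\sD_{\fr}$ for all $c\in\Z_p$.

\begin{remark}\label{nontrivrmk}
Modulo $[p]_q$, the elements $\nabla_i^p$ and $\Psi^p(f)$, for $f\in R$, are central. Thus $\sD_{\fr}/[p]_q$ is a finite module over its centre. For $d>0$ this fails for $\hD\ten\Z_p[\zeta_p]$, so the standard deformation is not trivial.
\end{remark}

\subsection{Infinitesimal automorphisms}

\begin{definition}
Let $\sN$ be the sheaf of $\Z_p$-linear endomorphisms $h$ of $\sO_X$ satisfying $[h,\hD]\subset\hD$.

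For a $p$-torsion-free $\Z_p$-module $Q$ with commuting operators $\pd/\pd x_i$, let $\cZ(Q)$ consist of the series $h=\sum_nh_n\xi^n\in Q[1/p]\llb\xi_1,\ldots,\xi_d\rrb$ for which $h_0\in Q$ and all $\pd h/\pd x_i$ and $\pd h/\pd\xi_i$ lie in $Q\llb\xi\rrb$.
\end{definition}

For any deformation and any $n\ge1$, the automorphisms modulo $t^{n+1}$ which are trivial modulo $t^n$ are those acting on $\sM$ as $1+t^nh$, with $h\in\sN$.

For the next two lemmas, take a chart $V=\Spf R$ and a dense affine open $W=\Spf R'\subset V$. Since $R/p\to R'/p$ is injective, $R'/R$ is $p$-torsion-free and $p$-adically separated. For $Q=R$ or $Q=R'/R$, write $\hD_Q$ for the $\hD(V)$-bimodule $\hD(V)$ or $\hD(W)/\hD(V)$, respectively. We identify it with $Q\llb\xi\rrb$ by $\sum b_n\pd^n\mapsto\sum b_n\xi^n$, so that
\[
[b,x_i]=\pd b/\pd\xi_i,\qquad[\pd_i,b]=\pd b/\pd x_i.
\]

\begin{lemma}\label{derlemma}
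Let $c\colon\hD(V)\to\hD_Q$ be a derivation, and $e\colon R\to Q$ an additive map with $e(af)=c(a)f+ae(f)$ for $a\in\hD(V)$, $f\in R$. There is a unique $h\in\cZ(Q)$ with
\[
h_0=e(1),\qquad\pd h/\pd\xi_i=c(x_i),\qquad\pd h/\pd x_i=-c(\pd_i),
\]
and if $h=0$ then $c$ and $e$ vanish. For $Q=R$, this gives an isomorphism $\sN(V)\cong\cZ(R)$, with inverse $h\mapsto\sum h_n\pd^n$.
\end{lemma}
\begin{proof}
Applying $c$ to $[x_i,x_j]=0$ shows that $\sum c(x_i)d\xi_i$ is closed in the variables $\xi$, so the first two equations have a unique solution in $Q[1/p]\llb\xi\rrb$. Applying $c$ to $[\pd_i,x_j]=\delta_{ij}$ shows that $\pd h/\pd x_i+c(\pd_i)$ is independent of $\xi$. Its constant term is $\pd_ie(1)+c(\pd_i)1=e(\pd_i1)=0$, giving the third equation.

Suppose that $h=0$ but $c\ne0$. After dividing $c$ by a power of $p$, we obtain a non-zero derivation $\hD(V)/p\to\hD_Q/p$ killing the $x_i$ and $\pd_i$. The centre $(R/p)^p\llb\pd^p\rrb$ acts centrally on the target, so the derivation also kills $(R/p)^{p^2}\llb\pd^{p^2}\rrb$. This subring and the $x_i,\pd_i$ generate $\hD(V)/p$, a contradiction. Thus $c=0$, and $e(f)=fe(1)=0$.

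Applied to all affine opens of $V$, this shows that $\sN(V)\to\cZ(R)$ is injective. Conversely, take $h\in\cZ(R)$. If $m\le n$ and $m_i<n_i$, then $h_nn!/m!$ lies in $\frac{(n-e_i)!}{m!}R$, where $e_i$ is the $i$th basis vector. Hence the operator $\sum n!h_n\pd^{[n]}$ converges, and its commutator
\[
\sum_m\Big(\sum_{n>m}h_n\frac{n!}{m!}\,\pd^{[n-m]}(f)\Big)\pd^m
\]
with a function $f$ lies in $\hD$. So does its commutator with $\pd_i$. Functions and the $\pd_i$ generate a dense subring of $\hD$, and derivations are continuous for the $I$-adic topology, so the operator lies in $\sN(V)$.
\end{proof}

We extend $\Psi^p$ to $R\llb\xi\rrb$ by giving the $\xi_i$ rank $1$.

\begin{lemma}\label{structlemma}
The map $\cZ(R')\to\cZ(R'/R)$ is surjective. The elements of $\cZ(R)$ are the sums
\[
h_0+\sum_{w\ge0}p^{-w}\Psi^{p^w}(f_w),\qquad h_0\in R,\quad f_w\in(\xi)R\llb\xi\rrb.
\]
\end{lemma}
\begin{proof}
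Let $Q$ be any of $R$, $R'$, $R'/R$. Fix $n\ne0$, and let $p^v$ be the largest power of $p$ dividing all $n_i$. The condition on $h_n$ is that $y:=p^vh_n$ lies in $Q$, with $\pd_iy\in p^vQ$ for all $i$.

Since the co-ordinates are \'etale, any $y\in Q$ is uniquely a sum $\sum_ax^a\Psi^{p^v}(r_a)$, with $0\le a_i<p^v$ and $r_a\in Q$. As $\pd_i\Psi^{p^v}\equiv0\bmod p^v$, the condition says that $a_ir_a\in p^vQ$ for all $a$ and $i$. Writing $p^{w(a)}:=\gcd(p^v,a_1,\ldots,a_d)$, the permitted terms are therefore
\[
h_n\xi^n=\sum_ap^{-w(a)}x^a\Psi^{p^v}(r'_a)\xi^n,
\]
with the $r'_a\in Q$ arbitrary. This gives surjectivity. Each $x^a\Psi^{p^v}(r'_a)\xi^n$ lies in the image of $\Psi^{p^{w(a)}}$, which gives the expression for $h$. Conversely, all such sums lie in $\cZ(R)$.
\end{proof}

\begin{proposition}\label{purityprop}
Let $\sD,\sD'$ be deformations on a chart $V$, and $f$ an isomorphism between them modulo $t^n$, for $n\ge1$. If $f$ lifts modulo $t^{n+1}$ over a dense affine open $W\subset V$, then it does so over $V$.
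\end{proposition}
\begin{proof}
Work modulo $t^{n+1}$, and let $g$ be a lift over $W$. Take an affine open $V'\subset V$, and set $W':=V'\cap W$ and $Q:=\sO(W')/\sO(V')$. For $a\in\sD(V')$, we can write $g(a)=a'+t^n\alpha$ with $a'\in\sD'(V')$ and $\alpha\in\hD(W')$. The class $c(a)\in\hD_Q$ of $\alpha$ depends only on $a$ modulo $t$. In the same way, the map on modules gives $e\colon\sO(V')\to Q$. Since $g$ respects products and $2n\ge n+1$, the pair $(c,e)$ satisfies the conditions of Lemma \ref{derlemma}.

For $V'=V$, we obtain an element of $\cZ(R'/R)$, which lifts to some $h\in\cZ(R')=\sN(W)$ by Lemma \ref{structlemma}. Replace $g$ by $(1-t^nh)\circ g$. Then $c(x_i)$, $c(\pd_i)$ and $e(1)$ vanish for $V$, and hence for every $V'$. By Lemma \ref{derlemma}, $c$ and $e$ vanish for every $V'$, so $g$ comes from a morphism over $V$. This lifts $f$, and is an isomorphism because it is the identity modulo $t$.
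\end{proof}

\begin{definition}
Say that $X$ is \emph{$D$-acyclic} if $\hD/p$ and all the sheaves $\Sym^mT_{X_0}$ have no higher cohomology.
\end{definition}

Affine formal schemes are $D$-acyclic. The use of the Cartier operator in the next proof is familiar from \cite{BKa,SV}.

\begin{proposition}\label{acyclicprop}
If $X$ is $D$-acyclic, then $\hD$ and $\sN$ have no higher \v Cech cohomology for any finite cover of $X$ by charts.
\end{proposition}
\begin{proof}
Both \v Cech complexes are $p$-torsion-free and $p$-adically complete, so we may reduce modulo $p$. Only $\sN/p$ then needs an argument.

Let $Y:=T^*X_0$, with fibre co-ordinates $\xi_i$. Regard forms on $Y$ as graded sheaves on $X_0$, giving $\xi_i$ and $d\xi_i$ weight $1$. Write $C$ for the Cartier operator on closed $1$-forms, and set $B_1:=d\sO_Y$, $B_{s+1}:=C^{-1}(B_s)$ and $B_{\infty}:=\bigcup B_s$. The map $C^s\colon B_{s+1}/B_s\to B_1$ is an isomorphism dividing weights by $p^s$. The weight $m$ part $B_{\infty,m}$, for $m\ge1$, is thus a finite extension of graded pieces of $B_1\cong\sO_Y/\sO_Y^p$, and has no higher cohomology.

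On a chart, $h\mapsto(h_0,d(h-h_0))$ gives an isomorphism
\[
\sN(V)/p\cong R/p\oplus\prod_{m\ge1}B_{\infty,m}(V).
\]
Injectivity follows from the definition of $\cZ(R)$. The image is given by Lemma \ref{structlemma}, because $p^{-1}\Psi^p$ induces a section of $C$ on $1$-forms. Since $C\colon B_{\infty}\to B_{\infty}$ is surjective with kernel $B_1$, we obtain a sequence
\[
0\to\prod_{m\ge1}\Sym^mT_{X_0}\to\hD/p\to\sN/p\xrightarrow{\ C\circ d\ }\prod_{m\ge1}B_{\infty,m}\to0
\]
which is exact on charts, the first map being $p$-curvature.

It remains to check that the last map is independent of co-ordinates. Modulo $p$, we have
\[
[h,x_i^p]=\Big(\frac{\pd}{\pd\xi_i}\Big)^{p-1}\frac{\pd h}{\pd\xi_i},\qquad
[h,\pd_i^p]=-\Big(\frac{\pd}{\pd x_i}\Big)^{p-1}\frac{\pd h}{\pd x_i}.
\]
Cartier's formula says that $C(\sum g_jdz_j)=\sum c_jdz_j$ with $c_j^p=-(\pd/\pd z_j)^{p-1}g_j$. Thus the symplectic form of $Y$ identifies $C(dh)$ with the derivation induced by $[h,-]$ on the centre of $\hD/p$, which is intrinsic.

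We therefore have an exact sequence of \v Cech complexes. These commute with products, so three of the four have no higher cohomology, and the same follows for $\sN/p$.
\end{proof}

\subsection{Lifting automorphisms via $\Lambda_p$-rings}

To integrate $h\in\sN$ we cannot use $\exp(t^nh)$, because of its denominators. Instead we use the Artin--Hasse exponential
\[
\AH(y,s):=\exp\Big(\sum_{k\ge0}\Psi^{p^k}(y)\,s^{p^k}/p^k\Big).
\]
By the Dieudonn\'e--Dwork lemma, this lies in $1+s\Sigma\llb s\rrb$ whenever $y$ lies in a $p$-torsion-free $\Lambda_p$-ring $\Sigma$ over $\Z_p$. It is a $p$-typical form of the total $\lambda$-operation, which produces $q$-exponentials in \cite[Remark 1.4]{Pri} and admissible series in \cite[\S 6]{KS}.

\begin{proposition}\label{liftprop}
For a chart $V$, any $h\in\sN(V)$ and any $n\ge1$, there is an automorphism of the deformation $\sD_{\fr}$ congruent to $1+t^nh$ modulo $t^{n+1}$. Consequently, every automorphism of $\sD_{\fr}$ modulo a power of $t$ lifts to an automorphism of $\sD_{\fr}$.
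\end{proposition}
\begin{proof}
The second statement follows from the first by removing leading terms in turn. Multiplication by $1+t^nh_0$ is an automorphism, so we may assume that $h=\sum_wp^{-w}\Psi^{p^w}(f_w)$, as in Lemma \ref{structlemma}.

We first construct a symbol. Write
\[
\Sigma:=R\llb t,\xi\rrb\subset\Sigma':=R[1/p]\llb t,\xi\rrb,
\]
and extend $\Psi^p$ by giving $q$ rank $1$. For $z$ any of the $x_i$ or $\xi_i$, we have operators $\gamma_z$ and $\nabla_z$ on both rings. Since $\gamma_z$ commutes with $\Psi^p$, we have $\nabla_z\Psi^{p^w}=[p^w]_qz^{p^w-1}\Psi^{p^w}\nabla_z$. The element
\[
\tilde h:=\sum_w\Psi^{p^w}(f_w)/[p^w]_q\in\Sigma'
\]
therefore lifts $h$ and satisfies $\nabla_z\tilde h\in\Sigma$. Set $\sigma:=\AH(\tilde h,t^n)\in\Sigma'$, so that $\sigma|_{\xi=0}=1$ and $\sigma\equiv1+t^nh\bmod t^{n+1}$.

The ideal $tz\Sigma'$ is stable under $\Psi^p$, and meets $\Sigma$ in $tz\Sigma$. For $z=x_i$, the latter uses that $x_i$ is not a zero divisor in $R/p$. The Dieudonn\'e--Dwork lemma thus gives
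\[
\gamma_z(\sigma)/\sigma=\AH(tz\nabla_z\tilde h,t^n)\in1+t^{n+1}z\Sigma.
\]
It follows that $\sigma\Sigma$ is stable under $\gamma_z$ and $\nabla_z$. Under the identification $\sigma\Sigma\cong\Sigma$, these reduce modulo $t$ to $1$ and $\pd/\pd z$. In particular, $\nabla_z^p(\sigma\Sigma)\subset\m\sigma\Sigma$.

Next we turn symbols into operators. The operator $\nabla_i^m/[m]_q!$ is the divided difference at the points $x_i,qx_i,\ldots,q^mx_i$. The Taylor expansion
\[
\gamma_i^j(f)=\sum_k((q^j-1)x_i)^k\pd_i^{[k]}(f)
\]
shows that it preserves $R\llb t\rrb$, and is a differential operator of finite order modulo each power of $t$. For $\tau=\sum\tau_m\xi^m\in\sigma\Sigma$, the elements $[m]_q!\,\tau_m=(\nabla_{\xi}^m\tau)|_{\xi=0}$ lie in $R\llb t\rrb$ and tend to $0$ in the $\m$-adic topology. Hence
\[
\Op(\tau):=\sum_m\tau_m\nabla^m
\]
is an endomorphism of $R\llb t\rrb$, and is a differential operator modulo each power of $\m$. Set $g:=\Op(\sigma)$. Then $g\equiv1+t^nh\bmod t^{n+1}$, so $g$ is invertible.

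It remains to show that $g$ normalises $\sD_{\fr}$. Define operators on $\sigma\Sigma$ by
\[
L_i:=\nabla_{x_i}+\xi_i\gamma_{x_i},\qquad N_i:=(1+tx_i\xi_i)\nabla_{\xi_i}.
\]
The $q$-Leibniz rule and the relation $\nabla_i^mx_i=q^mx_i\nabla_i^m+[m]_q\nabla_i^{m-1}$ give
\[
\nabla_i\Op(\tau)=\Op(L_i\tau),\qquad\Op(\tau)\nabla_i=\Op(\xi_i\tau),\qquad[\Op(\tau),x_i]=\Op(N_i\tau).
\]
The map $\Op$ is left $R\llb t\rrb$-linear, and by the middle formula it is continuous for the $(\m,\xi)$-adic topology.

Each $L_i$ is $A\llb\xi\rrb$-linear, with $L_i^p\equiv0\bmod(\m,\xi)$. We can therefore define $\theta\colon\sD_{\fr}(V)\to\sigma\Sigma$ by $\theta(\sum a_m\nabla^m):=\sum a_mL^m(\sigma)$, and then $\Op(\theta(u))=ug$. Modulo $t$, the map $\theta$ is the identification $\hD(V)=R\llb\xi\rrb$, so $\theta$ is bijective. Thus
\[
\Op(\sigma\Sigma)=\sD_{\fr}(V)\,g.
\]
For $f\in R$, Taylor's formula for differential operators gives
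\[
\Op(\tau)\circ f=\sum_k\pd^{[k]}(f)\Op(N^k\tau).
\]
The series $\sum_k\pd^{[k]}(f)N^k\tau$ converges in $\sigma\Sigma$, because $N_i^p\equiv0\bmod\m$. Thus $\Op(\sigma\Sigma)$ is stable under right multiplication by $R$ and the $\nabla_i$, and so by $\sD_{\fr}(V)$, since $\sigma\Sigma$ is $(t,\xi)$-adically complete.

We conclude that $g\sD_{\fr}(V)g^{-1}\subset\sD_{\fr}(V)$. Equality holds because conjugation by $g$ is the identity modulo $t$. The same $\sigma$ works over every affine open of $V$, so $g$ is an automorphism of sheaves.
\end{proof}

\begin{theorem}\label{rigidthm}
Let $X$ be $D$-acyclic, and $W\subset X$ a dense chart. Any two deformations on $X$ which are standard on $W$ are isomorphic.
\end{theorem}
\begin{proof}
It suffices to lift an isomorphism $f$ modulo $t^n$ to one modulo $t^{n+1}$, since we can start from the identity modulo $t$ and pass to the limit. Over $W$, we may regard $f$ as an automorphism of $\sD_{\fr}$ modulo $t^n$, so it lifts by Proposition \ref{liftprop}.

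Take a finite cover of $X$ by charts $V_{\alpha}$. Applying Proposition \ref{purityprop} to $W\cap V_{\alpha}\subset V_{\alpha}$ gives lifts $g_{\alpha}$ of $f$ over each $V_{\alpha}$. On overlaps, $g_{\alpha}^{-1}g_{\beta}=1+t^nh_{\alpha\beta}$ for a $1$-cocycle $h$ in $\sN$. This is a coboundary by Proposition \ref{acyclicprop}, so the $g_{\alpha}$ can be modified to agree.
\end{proof}

\section{Comparisons for $q$-crystals}

\subsection{Gluing standard deformations}

The $q$-crystalline site of $X$ consists of the $q$-PD pairs $(E,J)$ over $(A,(t))$, in the sense of \cite[\S 16]{BS}, equipped with a map $\Spf(E/J)\to X$.

\begin{definition}
Write $\Crys(X)$ for the category of coherent torsion $q$-crystals. These are the crystals on the $q$-crystalline site which are locally finitely presented and killed by a power of $\m$.

For a deformation $\sD$, write $\Nil(\sD)$ for the category of $\sD$-modules which are coherent over $\sD/I^k$ for some $k$.
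\end{definition}

By \cite[\S\S 1, 3]{Li}, torsion $q$-crystals on $X$ are equivalent to torsion crystals on the prismatic site of $X\ten\Z_p[\zeta_p]$ over $(A,[p]_q)$. When $X$ is affine, localisation at the central elements provided by Lemma \ref{powerlemma} identifies $\Nil(\sD)$ with the finitely generated $\sD(X)$-modules killed by a power of $I$.

A chart gives an object $R_{\fr}:=R\llb t\rrb$ of the site. We use the following results; see \cite[Lemmas 16.10 and 16.21]{BS}, \cite[Proposition 1.1.2 and Theorem 1.3.3]{Cha} and \cite[\S 2]{Li}.
\begin{enumerate}
\item[(a)] For two systems $\fr,\fr'$ of co-ordinates on $V$, the coproduct $\Pi_{\fr,\fr'}$ of $R_{\fr}$ and $R_{\fr'}$ exists, and is the $\m$-adic completion of a free $R_{\fr}$-module. Modulo $t$, it is the completed divided power envelope of the diagonal of $V$.
\item[(b)] Evaluation on $R_{\fr}$ identifies crystals on $V$ with $R_{\fr}$-modules carrying a stratification over $\Pi:=\Pi_{\fr,\fr}$.
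\item[(c)] The operators $\nabla_i$ of the second factor extend to $\Pi$, linearly over the first factor.
\end{enumerate}
The next lemma is the version for torsion modules of \cite[\S 2]{Cha}.

\begin{lemma}\label{locallemma}
For a chart $V$, evaluation gives an $A$-linear equivalence $\Crys(V)\simeq\Nil(\sD_{\fr})$, compatible with restriction. For a crystal killed by $t$, the resulting $\hD$-module is canonically independent of the co-ordinates.
\end{lemma}
\begin{proof}
The dual $\Pi^*$ of $\Pi$ over the first factor is an algebra acting on $R_{\fr}$. By (a), it is $t$-torsion-free and complete, with reduction $\hD(V)$, so the action is faithful. By (c), composing $\nabla^n$ with the codiagonal $\Pi\to R_{\fr}$ gives elements of $\Pi^*$ lifting the $\pd^n$. They tend to $0$ pointwise, because each $\nabla_i$ is locally nilpotent on $\Pi/\m$, so they form a topological basis. Thus $\Pi^*=\sD_{\fr}(V)$.

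If $M$ is killed by a power of $\m$, then $M\ten\Pi$ is a direct sum of copies of $M$. As in \cite[\S 4]{BO}, a stratification on $M$ is then the same as an action of $\Pi^*$ in which every element has open annihilator. With (b), this gives the equivalence.

For crystals killed by $t$, statement (a) identifies both the stratification and the change of co-ordinates with those of the usual crystalline theory.
\end{proof}

Chatzistamatiou \cite{Cha} observed that a change of co-ordinates gives an isomorphism between the algebras $\sD_{\fr}$, defined up to inner automorphisms. We need the following global form.

\begin{proposition}\label{glueprop}
Let $X$ be $D$-acyclic, with a finite cover by charts $V_{\alpha}$. There is a deformation $(\sD,\sM)$ which is standard on each $V_{\alpha}$, with an $A$-linear equivalence $\Crys(X)\simeq\Nil(\sD)$. This takes the structure sheaf modulo $\m^k$ to $\sM/\m^k$, and is the usual equivalence on objects killed by $t$.
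\end{proposition}
\begin{proof}
Write $\sD_{\alpha}$ for the standard deformation on $V_{\alpha}$. Write $\omega_{\alpha}$ for evaluation, regarded as an exact functor from crystals on opens of $V_{\alpha}$ to sheaves of $A$-modules. By Lemma \ref{locallemma}, it is pro-represented by the crystals $P_{\alpha,k}$ with $\omega_{\alpha}P_{\alpha,k}=\sD_{\alpha}/I^k$, and its sheaf of endomorphisms is $\sD_{\alpha}$.

Over $V_{\alpha\beta}:=V_{\alpha}\cap V_{\beta}$, natural transformations $\omega_{\beta}\to\omega_{\alpha}$ correspond to elements of $\varprojlim_k\Gamma(V_{\alpha\beta},\omega_{\alpha}P_{\beta,k})$. We have exact sequences
\[
0\to\omega_{\alpha}(tP_{\beta,k})\to\omega_{\alpha}(P_{\beta,k})\to\hD/I^k\to0,
\]
with surjective transition maps on the left, and $V_{\alpha\beta}$ is affine. Thus $1\in\hD$ lifts to a transformation $\varepsilon_{\alpha\beta}$ which is the identity on objects killed by $t$. By exactness, $\varepsilon_{\alpha\beta}$ is an isomorphism on all objects.

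Choose these for $\alpha<\beta$. Then $\varepsilon_{\alpha\beta}\varepsilon_{\beta\gamma}\varepsilon_{\alpha\gamma}^{-1}$ lies in $1+t\sD_{\alpha}$. If all these elements are $1$ modulo $t^n$, their coefficients of $t^n$ form a $2$-cocycle in $\hD$. By Proposition \ref{acyclicprop}, we can remove it by multiplying the $\varepsilon_{\alpha\beta}$ by elements of $1+t^n\sD_{\alpha}$. In the limit, the $\varepsilon_{\alpha\beta}$ satisfy the cocycle condition. They then glue the functors $\omega_{\alpha}$, their endomorphism sheaves $\sD_{\alpha}$, and the limits $\sM_{\alpha}$ of their values on the structure sheaf modulo $\m^k$.
\end{proof}

\begin{theorem}\label{recogthm}
Let $X$ be $D$-acyclic, and $\sD$ a deformation which is standard on one dense chart. Then $\sD$ is standard on every chart, and there is an equivalence $\Crys(X)\simeq\Nil(\sD)$ with the properties in Proposition \ref{glueprop}.
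\end{theorem}
\begin{proof}
Given any chart, apply Proposition \ref{glueprop} to a cover containing both it and the dense chart. The resulting deformation is isomorphic to $\sD$ by Theorem \ref{rigidthm}.
\end{proof}

\subsection{Non-commutative co-ordinates}

We will construct deformations from non-commutative deformations of $\sO_X$, as follows.

\begin{lemma}\label{nclemma}
Let $\sO_q$ be a $t$-torsion-free, $t$-adically complete sheaf of associative $A$-algebras with $\sO_q/t=\sO_X$. Take a dense chart $W$, and an isomorphism $\sO_q|_W\cong\sO_W\llb t\rrb$ of sheaves of $A$-modules lifting the identity. Let $\sD$ be the sheaf of $A$-linear endomorphisms of $\sO_q$ whose restrictions to $W$ lie in $\sD_{\fr}$.

Suppose that $\sD$ contains left multiplication by every section of $\sO_q$, and that $T_X$ is generated by vector fields which lift to $\sD$. Then $(\sD,\sO_q)$ is a deformation, and is standard on $W$.
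\end{lemma}
\begin{proof}
Let $V=\Spf R$ be a chart so small that its vector fields $\pd_i$ have lifts $\tilde\pd_i\in\sD(V)$, and write $V\cap W=\Spf R'$. Since $\sD_{\fr}$ is complete and saturated, $\sD(V)$ is $t$-adically complete and $\sD(V)/t$ embeds in $\End(\sO_V)$. We must show that the image is $\hD(V)$.

An element of the image has the form $\sum a_n\pd^n$ with $a_n\in R'$, and preserves $R$. Evaluating on $x^n$, we see by induction that $n!a_n\in R$. Since $R'/R$ is torsion-free, $a_n\in R$.

Conversely, given $a_n\in R$, choose lifts $\tilde a_n\in\sO_q(V)$. The series $\sum\tilde a_n\tilde\pd^n$ converges as an endomorphism of $\sO_q|_V$, because $\tilde\pd_i^p\sO_q\subset\m\sO_q$. It converges $I$-adically in $\sD_{\fr}(V\cap W)$ to the same operator, so gives a lift of $\sum a_n\pd^n$ to $\sD(V)$.
\end{proof}

\section{Comparisons for quantum groups}

Let $G$ be a split, simply connected, almost simple group over $\Z_p$, with Lie algebra $\g$, weight lattice $P$, simple roots $\alpha_i$ and Weyl group $\mathsf{W}$. Write $\g_0:=\g/p$, write $\rho$ for the half-sum of the positive roots, and let $B$ be the negative Borel subgroup. Normalise the invariant form so that short roots have $(\alpha,\alpha)=2$, and set $q_i:=q^{(\alpha_i,\alpha_i)/2}$.

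From now on, we assume that \emph{$p$ is greater than the Coxeter number of $G$}. Then $p$ is prime to $|\mathsf{W}|$, to the $(\alpha_i,\alpha_i)$ and to the index of the root lattice. Thus $q^{(\lambda,\mu)}\in A$ for $\lambda,\mu\in P$, each $q_i-q_i^{-1}$ is a unit multiple of $t$, and the form identifies $P\ten\Z_p$ with the Cartan subalgebra of $\g$.

\subsection{Integral forms}

We take the quantum group over the fraction field of $A$, with generators $E_i$, $F_i$ and $K_{\mu}$ for $\mu\in P$. We follow the conventions of \cite{Jan}, so for $K_i:=K_{\alpha_i}$ we have
\begin{equation}\label{coprod}
\begin{aligned}
\Delta E_i^{(n)}&=\sum_{a+b=n}q_i^{ab}E_i^{(a)}K_i^b\ten E_i^{(b)},\\
\Delta F_i^{(n)}&=\sum_{a+b=n}q_i^{ab}F_i^{(a)}\ten F_i^{(b)}K_i^{-a}
\end{aligned}
\end{equation}
on divided powers. Finite-dimensional representations are of type $1$, and $L(\lambda)$ is the simple one of highest weight $\lambda$. For vectors $v,w$ of weights $\nu,\kappa$, the braiding is
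\[
w\ten v\mapsto q^{-(\kappa,\nu)}\Theta(v\ten w),\qquad\Theta=1-\sum_i(q_i-q_i^{-1})F_i\ten E_i+\cdots
\]
by \cite[Theorem 7.3]{Jan}. Each omitted term involves a product of at least two $F_j$ on the left, and of at least two $E_j$ on the right.

\begin{definition}
Let $U$ be the $A$-subalgebra generated by the $E_i$, $F_i$, $K_{\mu}$ and $H_{\mu}:=(K_{\mu}-1)/t$. Let $U_0$ be its quotient by the ideal generated by the central elements with counit $0$.
\end{definition}

Thus $U$ is a Hopf algebra of De Concini--Kac type, with no divided powers, and $U_0$-modules are the $U$-modules with trivial central character. The following is an integral form of standard facts.

\begin{lemma}\label{formlemma}
We have $U/t=U(\g)$, and $U_0/\m=U(\g_0)\ten_{U(\g_0)^G}\bF_p$.
\end{lemma}
\begin{proof}
The images of $E_i,F_i,H_{\mu}$ generate $U/t$ and satisfy the Chevalley--Serre relations. These relations present $\g$ over $\Z_p$. Indeed, Kostant's description of the homology of the positive nilpotent subalgebra holds modulo $p$ under our hypothesis \cite[\S 2]{FP}. That subalgebra thus has generators in weights $\alpha_i$, and relations in the weights $(1-\langle\alpha_j,\alpha_i^{\vee}\rangle)\alpha_i+\alpha_j$, where the free Lie algebra is spanned by the Serre elements. We obtain a surjection $U(\g)\to U/t$. It is injective because $U/t$ acts on the Weyl modules over $\Z_p$, and $U(\g)$ acts faithfully on their sum.

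The centre of $U$ maps to $U(\g)^G$, and it remains to show that it maps onto $U(\g_0)^G$. The root vectors $E_{\beta},F_{\beta}$ lie in $U$, since the braid automorphisms only involve divided powers of order less than $p$. By \cite[8.30]{Jan}, $\Theta$ is a product of series with terms in $A\,F_{\beta}^{(n)}\ten E_{\beta}^n=A\,F_{\beta}^n\ten E_{\beta}^{(n)}$. For a Weyl module $M$ over $A$, the double braiding with $M$ is therefore an element of $\End_A(M)\ten U$. Its quantum trace over $M$ is central, with eigenvalues given by the character of $M$ \cite{Dri}. Taking linear combinations, every $\sum c_{\nu}e^{\nu}\in\Z_p[P]^{\mathsf{W}}$ gives a central element of $U$ acting on $L(\mu)$ as $\sum c_{\nu}q^{2(\nu,\mu+\rho)}$.

Take $f\in\Sym^m(P\ten\Z_p)^{\mathsf{W}}$. By averaging, $f$ is the leading term of an invariant element in the $m$th power of the augmentation ideal of $\Z_p[P]$. The associated central element $z$ acts on $L(\mu)$ as $(2t)^mf(\mu+\rho)$ modulo $t^{m+1}$. Faithfulness of the action of $U/t$, used $m$ times, shows that $z\in t^mU$. Then $z/(2t)^m$ is central, and its reduction has Harish-Chandra image $f$. This suffices, because $U(\g_0)^G\cong\Sym(P/p)^{\mathsf{W}}$ \cite[\S 3.1]{BMR} and $p\nmid|\mathsf{W}|$.
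\end{proof}

Write $c_{\xi,v}$ for the matrix coefficient $u\mapsto\xi(uv)$. Let $O_q(G)$ be the integral quantised co-ordinate ring, spanned over $A$ by the matrix coefficients of weight-graded lattices stable under divided powers. It is flat over $A$, with $O_q(G)/t=\Z_p[G]$ \cite{Lus}. It is a $U$-module algebra via $uc_{\xi,v}=c_{\xi,uv}$, deforming the action of $\g$ by right translation. The \emph{Heisenberg double} is the smash product $O_q(G)\#U$.

Let $\cR_n\subset O_q(G)$ consist of the elements $c_{\xi,v}$ with $v\in L(n\rho)$ and $\xi$ supported on the highest weight space. This is a dual Weyl module, and $\cR:=\bigoplus_{n\ge0}\cR_n$ is a flat deformation of the homogeneous co-ordinate ring of the flag variety $B\backslash G$ for the ample line bundle given by $\rho$ \cite{APW}.

\subsection{Quantum torus charts}

Let $X$ be the $p$-adic completion of either $G$ or $B\backslash G$, and let $C$ be $O_q(G)$ or $\cR$ accordingly.

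For $s\in C$, Lemma \ref{powerlemma} shows that $s^{p^k}$ is central and $U$-invariant in $C/\m^k$. Inverting these elements gives a sheaf of flat $A/\m^k$-algebras on $X$ with an action of $U$. For the flag variety, we take $s$ homogeneous and pass to degree $0$, as usual. Write $\sO_q$ for the limit of these sheaves over $k$, so that $\sO_q/t=\sO_X$.

The next proof uses two known devices: Feigin's homomorphism to a quantum torus \cite{Ber}, and the expression of Chevalley generators as twisted inner derivations, as in \cite{Jos}.

\begin{proposition}\label{chartprop}
There is a dense chart $W\subset X$, with an $A$-linear isomorphism $\sO_q|_W\cong\sO_W\llb t\rrb$ lifting the identity, under which left multiplications, right multiplications and the action of $U$ all lie in $\sD_{\fr}$.
\end{proposition}
\begin{proof}
Choose a reduced word $(i_1,\ldots,i_{\ell})$ for the longest element of $\mathsf{W}$. Write $u_i^{\pm}$ for the simple root subgroups, and $T$ for the maximal torus. The map
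\[
\bG_m^{\ell}\to B\backslash G,\qquad z\mapsto Bu_{i_1}^+(z_1)\cdots u_{i_{\ell}}^+(z_{\ell})
\]
is an open immersion. Indeed, it factors through a standard open chart of the Bott--Samelson variety, and lands in the locus where the Bott--Samelson map is an isomorphism, since $u_i^+(z)\in Bs_iB$ for $z$ invertible. Applying this to both unipotent factors of the big cell gives an open immersion
\[
\bG_m^{\ell}\times T\times\bG_m^{\ell}\to G,\qquad(y,\tau,z)\mapsto\prod_ku_{i_k}^-(y_k)\cdot\tau\cdot\prod_ku_{i_k}^+(z_k).
\]
In either case $X$ contains a dense open torus, and we take a basis of its characters as co-ordinates.

Set $\Gamma:=\Z^{\ell}\oplus P\oplus\Z^{\ell}$. For $c=(m,\lambda,n)\in\Gamma$ with $m,n\ge0$, write
\[
u_c:=F_{i_1}^{(m_1)}\cdots F_{i_{\ell}}^{(m_{\ell})}\,1_{\lambda}\,E_{i_1}^{(n_1)}\cdots E_{i_{\ell}}^{(n_{\ell})},
\]
where $1_{\lambda}$ is projection to weight $\lambda$. Expanding by \eqref{coprod} and moving each $K_i$ next to the projection gives
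\[
\Delta u_c=\sum_{c'+c''=c}q^{\beta(c',c'')}u_{c'}\ten u_{c''},
\]
for a bilinear form $\beta\colon\Gamma\times\Gamma\to\Z$. Thus $f\mapsto\sum_cf(u_c)x^c$ is a homomorphism from $O_q(G)$ to the quantum torus $A[\Gamma]$, with product $x^c\star x^{c'}=q^{\beta(c,c')}x^{c+c'}$. Modulo $t$, it is restriction to the open torus of $G$. On $\cR_j$, only terms with $m=0$ and $\lambda=j\rho$ occur, so fractions of degree $0$ involve only the last $\ell$ variables.

After localising, this homomorphism identifies $\sO_q$ over the open torus of $X$ with the localised quantum torus, since it does so modulo $t$. The underlying sheaf of $A$-modules is $\sO\llb t\rrb$, because modulo $\m^k$ the product $\star$ agrees with the commutative one whenever a factor lies in $A[p^k\Gamma]$.

Left and right multiplication by $x^c$ are each given by $x^c$ times a monomial in the $\gamma_j^{\pm1}$, so they lie in $\sD_{\fr}$. For a Laurent polynomial $s$, multiplication by $s$ on either side is invertible in $\sD_{\fr}$ wherever $s$ is invertible modulo $t$. By $\m$-adic completeness, all left and right multiplications lie in $\sD_{\fr}$. The element $K_{\mu}$ multiplies $x^c$ by $q^{(\mu,\lambda-\sum n_k\alpha_{i_k})}$, so is a product of powers of the $\gamma_j$. Thus $K_{\mu}\in\sD_{\fr}$, and $H_{\mu}\in\sD_{\fr}$ by saturation.

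To treat $E_i$ and $F_i$, take $f=c_{\xi,v}$ and $g=c_{\eta,w}$, where $v,w$ have weights $\nu,\kappa$ and $\xi,\eta$ are supported in weights $\mu,\lambda$. Suppose either that $\xi F_j=0$ for all $j$, or that $\eta E_j=0$ for all $j$. Then $(\xi\ten\eta)\Theta=\xi\ten\eta$. Since the braiding is a morphism of representations, we get
\begin{equation}\label{braid}
gf=q^{(\lambda,\mu)-(\kappa,\nu)}\Big(fg-\sum_j(q_j-q_j^{-1})(F_jf)(E_jg)+\cdots\Big).
\end{equation}

Let $v^+,v^-$ generate the highest and lowest weight spaces of the Weyl module in $L(\rho)$, with dual functionals $\xi^+,\xi^-$. Set $b:=c_{\xi^+,v^-}$. Set $a:=c_{\xi^-,v^+}$ if $C=O_q(G)$, and $a:=c_{\xi^+,v^+}$ if $C=\cR$. These are non-zero modulo $\m$, and we let $W$ be the part of the open torus where both are invertible.

Formula \eqref{braid} applies with $g=a$ or $g=F_ia$, for $f\in C$ as above. With $r:=(\lambda,\mu)-(\rho,\nu)$, it gives
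\[
af=q^rfa,\qquad(F_ia)f=q^{r+(\alpha_i,\nu)}\big(f(F_ia)-(q_i-q_i^{-1})(F_if)a\big).
\]
It also applies with $f=b$ or $f=E_ib$, for $g\in C$. With $r':=(\lambda+\kappa,\rho)$, it gives
\[
gb=q^{r'}bg,\qquad g(E_ib)=q^{r'-(\kappa,\alpha_i)}\big((E_ib)g-(q_i-q_i^{-1})b(E_ig)\big).
\]
Setting $y_i:=(F_ia)a^{-1}$ and $y_i':=b^{-1}(E_ib)$ in $\sO_q(W)$, these rearrange to
\[
(q_i-q_i^{-1})F_i(f)=fy_i-y_iK_i^{-1}(f),\qquad(q_i-q_i^{-1})E_i(g)=y_i'g-K_i(g)y_i'.
\]
These identities extend to all sections of $\sO_q|_W$, since modulo $\m^k$ denominators can be taken central and invariant. Their right-hand sides are operators in $\sD_{\fr}$, so $E_i,F_i\in\sD_{\fr}$ by saturation.
\end{proof}

\begin{definition}
Let $(\sD^{\mathrm{qu}},\sO_q)$ be the deformation given by Lemma \ref{nclemma} and Proposition \ref{chartprop}. The lemma applies because $\g$ generates $T_X$.
\end{definition}

The proof of Lemma \ref{nclemma} shows that $\sD^{\mathrm{qu}}$ is topologically generated by left multiplications and the action of $U$, so it does not depend on the reduced word.

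\subsection{Localisation on the $q$-crystalline site}

We will use the following results for the flag variety $X_0$. The sheaves $\Sym^mT_{X_0}$ have no higher cohomology \cite{KLT}. We have
\[
\oR\Gamma(X_0,D_0)=U(\g_0)\ten_{U(\g_0)^G}\bF_p.
\]
The functor $\oR\Gamma$ is an equivalence from the bounded derived category of coherent $D_0$-modules to that of finitely generated modules over this ring, with inverse $D_0\ten^{\oL}-$. These last two statements are \cite[Proposition 3.4.1 and Theorem 3.2]{BMR}; they are proved there over $\overline{\bF}_p$, and descend to $\bF_p$ by faithful flatness.

\begin{definition}
Let $\cH$ be $O_q(G)\#U$ if $X=G$, and $U_0$ if $X=B\backslash G$. Let $I_{\cH}\subset\cH$ be the ideal generated by $\m$ and by lifts of the elements $e^p-e^{[p]}$, for $e\in\g_0$. Write $\widehat{\cH}$ for the $I_{\cH}$-adic completion. Write $\Nil(\cH)$ for the category of \emph{nilpotent} modules, meaning finitely generated modules killed by a power of $I_{\cH}$.
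\end{definition}

Thus $\Nil(U_0)$ consists of the $U_0$-modules of finite length over $A$ whose composition factors are restricted representations of $\g_0$.

\begin{lemma}\label{sectionslemma}
In both cases $X$ is $D$-acyclic, and $\Gamma(X,\sD^{\mathrm{qu}})\cong\widehat{\cH}$.
\end{lemma}
\begin{proof}
By Lemma \ref{formlemma} and the results just quoted, $\cH/\m=\oR\Gamma(X_0,D_0)$ in both cases. For the flag variety, $D_0$ is coherent over $T^*X_0$, which is proper over $\g_0^*$ with the zero section as fibre over $0$. The theorem on formal functions then shows that $\hD/p$ has no higher cohomology, and that its ring of sections is the $I_{\cH}$-adic completion of $\cH/\m$. For $G$, the same holds because $G$ is affine. In particular, $X$ is $D$-acyclic.

Write $S:=\Gamma(X,\sD^{\mathrm{qu}})$. For $G$, the action on $\sO_q$ gives a map $\cH\to S$. For the flag variety, we must check that a central element $z\in U$ with counit $0$ kills $\sO_q$. It acts on $\cR_n$ by a scalar. When $p^k\mid n$, that scalar lies in $\m^k$, because the basis element $(c_{\xi^+,v^+})^n$ of $\cR_n$ is invariant modulo $\m^k$. Every local section of $\sO_q/\m^k$ is a fraction with numerator in such a degree and invariant denominator, so $z$ kills it.

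By $D$-acyclicity, $S$ is $\m$-adically complete, $(t,p)$ is a regular sequence on it, and $S/\m=\Gamma(X,\hD/p)$. Since $\cH/\m\to S/\m$ is injective, the graded ring $\mathrm{gr}_{\m}\cH$ is polynomial over $\cH/\m$ in $t$ and $p$, just as $\mathrm{gr}_{\m}S$ is over $S/\m$. The rings $\cH/\m^k$ and $S/\m^k$ are Noetherian, and by Lemma \ref{powerlemma} their $I_{\cH}$-adic topologies are defined by central elements. Completion is therefore exact on finitely generated modules. Induction on $k$ shows that $S/\m^k$ is the completion of $\cH/\m^k$, and the result follows in the limit.
\end{proof}

\begin{theorem}\label{mainthm}
Let $G$ be split, simply connected and almost simple over $\Z_p$, with $p$ greater than its Coxeter number. For $X=G$ or $X=B\backslash G$, the deformation $\sD^{\mathrm{qu}}$ is standard on every chart, and $\Crys(X)\simeq\Nil(\sD^{\mathrm{qu}})$. Taking global sections, derived in the second case, gives $\Z_p\llb q-1\rrb$-linear equivalences
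\begin{align*}
\Crys(G)&\simeq\Nil(O_q(G)\#U),\\
D^b(\Crys(B\backslash G))&\simeq D^b(\Nil(U_0)).
\end{align*}
They take the structure sheaf modulo $\m^k$ to $O_q(G)/\m^k$ and to the trivial module $A/\m^k$, respectively.
\end{theorem}
\begin{proof}
Write $\sD:=\sD^{\mathrm{qu}}$ and $S:=\Gamma(X,\sD)=\widehat{\cH}$. Since $X$ is $D$-acyclic and $\sD$ is standard on a dense chart, the first assertions follow from Theorem \ref{recogthm}. As $G$ is affine, Lemma \ref{sectionslemma} then gives the first equivalence.

Now let $X$ be the flag variety. Write $\mathcal{T}_S$ and $\mathcal{T}_{\sD}$ for the full subcategories of the derived categories of all $S$-modules and all $\sD$-modules consisting of complexes with bounded cohomology lying in $\Nil$. Both are generated as triangulated categories by modules killed by $\m$. Consider the adjoint functors $\sD\ten^{\oL}_S-$ and $\oR\Gamma$. For a bounded complex $N$ of $S/\m$-modules with nilpotent cohomology, we have
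\[
\sD\ten^{\oL}_SN\simeq(\hD/p)\ten^{\oL}_{S/\m}N\simeq(\hD/p)\ten^{\oL}_{U_0/\m}N\simeq D_0\ten^{\oL}_{U_0/\m}N.
\]
The first step holds because $(t,p)$ is regular on $S$ and $\sD$. The other two hold because completion is flat and does not change modules killed by a power of the $p$-curvatures. On the generators, the unit and counit are thus those of \cite[Theorem 3.2]{BMR}, so are isomorphisms. Hence $\oR\Gamma\colon\mathcal{T}_{\sD}\to\mathcal{T}_S$ is an equivalence.

It remains to identify these categories with $D^b(\Nil(\sD))$ and $D^b(\Nil(U_0))$, which amounts to comparing Ext groups. The ideal $I$ in each of the Noetherian rings $S$ and $\sD(V)$ is generated by a centralising sequence, so has the Artin--Rees property \cite[4.2.7]{MR}. Injective hulls of $I$-power torsion modules are therefore $I$-power torsion, which deals with $S$.

On $X$, every ind-object of $\Nil(\sD)$ embeds in a finite sum of sheaves $j_*\widetilde{E}$, where $j\colon V\to X$ is a chart and $E$ is an $I$-power torsion injective $\sD(V)$-module. These sheaves are injective among ind-objects. Restriction maps $\sD(V)\to\sD(V')$ between charts are flat, being flat modulo $\m$. For $M\in\Nil(\sD)$, a resolution of $M(V)$ by finitely generated free modules thus gives one of $M|_V$. Since $j$ is affine, we get
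\[
\oR\Hom_{\sD}(M,j_*\widetilde{E})\simeq\oR\Hom_{\sD(V)}(M(V),E),
\]
which is concentrated in degree $0$. The same resolutions therefore compute Ext groups in both categories.

Finally, the structure sheaf modulo $\m^k$ corresponds to $\sO_q/\m^k$. On the flag variety its cohomology is $A/\m^k$, because $\oR\Gamma(X_0,\sO)=\bF_p$.
\end{proof}

\begin{corollary}\label{symcor}
The algebra $\widehat{U}_0$ is isomorphic to the ring of global sections of the sheaf obtained in Proposition \ref{glueprop} by gluing standard deformations, for any finite cover of $B\backslash G$ by charts.

For every $g\in G(\Z_p)$ and $a\in\Z_p^{\times}$, there is a $\Z_p$-algebra automorphism of $\widehat{U}_0$ which sends $q$ to $q^a$ and reduces modulo $q-1$ to the adjoint action of $g$.
\end{corollary}
\begin{proof}
The glued sheaf and $\sD^{\mathrm{qu}}$ are both standard on any non-empty member of the cover, which is dense. The first statement thus follows from Theorem \ref{rigidthm} and Lemma \ref{sectionslemma}.

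On a chart, the automorphism $q\mapsto q^a$ of $R\llb t\rrb$ conjugates $\nabla_i$ to
\[
\frac{1}{(q^a-1)x_i}(\gamma_i^a-1)=\frac{t}{q^a-1}\,\nabla_i\sum_{k\ge1}\binom ak(\gamma_i-1)^{k-1}.
\]
This is an element of $\sD_{\fr}$ lifting $\pd_i$, so the automorphism normalises $\sD_{\fr}$. Translating $\sD^{\mathrm{qu}}$ by $g$ and twisting its $A$-algebra structure by $q\mapsto q^a$ therefore gives another deformation which is standard on every chart. It is isomorphic to $\sD^{\mathrm{qu}}$ by Theorem \ref{rigidthm}, and we take global sections.
\end{proof}

\begin{remark}
The equivalence $\Crys(X)\simeq\Nil(\sD^{\mathrm{qu}})$ is $A$-linear, so it restricts to objects over $\Z_p[\zeta_{p^r}]$ for all $r$ at once, and to objects over $\bF_p\llb q-1\rrb$. It also transports the operations on crystals. For instance, nilpotent modules over the Heisenberg double acquire a symmetric tensor product, and a Frobenius pullback which is semilinear for $q\mapsto q^p$.
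\end{remark}

\begin{remark}[Choices and coproducts]\label{finalrmk}
The isomorphism in Theorem \ref{rigidthm} is not unique: at each order, the choices form a torsor under $\Gamma(X,\sN)$. We have not singled out one of them, and do not claim that the automorphisms of Corollary \ref{symcor} form a group action. Nor have we compared the coproduct of $O_q(G)$ with pullback of crystals along the multiplication of $G$; that would need a version of Theorem \ref{rigidthm} for the nerve of $G$. We also leave open the corresponding comparison over $\Z[1/N]\llb q-1\rrb$, for $q$-connections with no nilpotence condition.
\end{remark}

\begin{thebibliography}{BMR}

\bibitem[APW]{APW} H.~H. Andersen, P.~Polo and K.~Wen. Representations of quantum algebras. \emph{Invent. Math.}, 104:1--59, 1991.

\bibitem[Ber]{Ber} A.~Berenstein. Group-like elements in quantum groups, and Feigin's conjecture. arXiv:q-alg/9605016.

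\bibitem[BKa]{BKa} R.~Bezrukavnikov and D.~Kaledin. Fedosov quantization in positive characteristic. \emph{J. Amer. Math. Soc.}, 21:409--438, 2008.

\bibitem[BKr]{BKr} E.~Backelin and K.~Kremnizer. Localization for quantum groups at a root of unity. \emph{J. Amer. Math. Soc.}, 21:1001--1018, 2008.

\bibitem[BMR]{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c and D.~Rumynin. Localization of modules for a semisimple Lie algebra in prime characteristic. \emph{Ann. of Math.}, 167:945--991, 2008.

\bibitem[BO]{BO} P.~Berthelot and A.~Ogus. \emph{Notes on crystalline cohomology}. Princeton University Press, 1978.

\bibitem[BS]{BS} B.~Bhatt and P.~Scholze. Prisms and prismatic cohomology. \emph{Ann. of Math.}, 196:1135--1275, 2022.

\bibitem[Cha]{Cha} A.~Chatzistamatiou. $q$-crystals and $q$-connections. arXiv:2010.02504.

\bibitem[Dri]{Dri} V.~G. Drinfeld. On almost cocommutative Hopf algebras. \emph{Leningrad Math. J.}, 1:321--342, 1990.

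\bibitem[Dup]{Dup} N.~Dupr\'e. A Beilinson--Bernstein theorem for analytic quantum groups. arXiv:1811.05417.

\bibitem[FP]{FP} E.~M. Friedlander and B.~J. Parshall. Cohomology of infinitesimal and discrete groups. \emph{Math. Ann.}, 273:353--374, 1986.

\bibitem[GLQ]{GLQ} M.~Gros, B.~Le~Stum and A.~Quir\'os. Twisted differential operators and $q$-crystals. arXiv:2004.14320.

\bibitem[Hay]{Hay} T.~Hayashi. $q$-analogues of Clifford and Weyl algebras: spinor and oscillator representations of quantum enveloping algebras. \emph{Comm. Math. Phys.}, 127:129--144, 1990.

\bibitem[Jan]{Jan} J.~C. Jantzen. \emph{Lectures on quantum groups}. Graduate Studies in Mathematics 6, Amer. Math. Soc., 1996.

\bibitem[Jos]{Jos} A.~Joseph. \emph{Quantum groups and their primitive ideals}. Springer, 1995.

\bibitem[KLT]{KLT} S.~Kumar, N.~Lauritzen and J.~F. Thomsen. Frobenius splitting of cotangent bundles of flag varieties. \emph{Invent. Math.}, 136:603--621, 1999.

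\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman. Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants. \emph{Commun. Number Theory Phys.}, 5:231--352, 2011.

\bibitem[Li]{Li} K.~Li. Prismatic and $q$-crystalline sites of higher level. arXiv:2102.08151.

\bibitem[LR]{LR} V.~A. Lunts and A.~L. Rosenberg. Localization for quantum groups. \emph{Selecta Math.}, 5:123--159, 1999.

\bibitem[Lus]{Lus} G.~Lusztig. Study of a $\mathbf{Z}$-form of the coordinate ring of a reductive group. \emph{J. Amer. Math. Soc.}, 22:739--769, 2009.

\bibitem[MR]{MR} J.~C. McConnell and J.~C. Robson. \emph{Noncommutative Noetherian rings}. Graduate Studies in Mathematics 30, Amer. Math. Soc., 2001.

\bibitem[MT]{MT} M.~Morrow and T.~Tsuji. Generalised representations as $q$-connections in integral $p$-adic Hodge theory. arXiv:2010.04059.

\bibitem[Pri]{Pri} J.~P. Pridham. On $q$-de Rham cohomology via $\Lambda$-rings. \emph{Math. Ann.}, 375:425--452, 2019.

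\bibitem[Sch]{Sch} P.~Scholze. Canonical $q$-deformations in arithmetic geometry. \emph{Ann. Fac. Sci. Toulouse Math. (6)}, 26:1163--1192, 2017.

\bibitem[SV]{SV} A.~Stewart and V.~Vologodsky. On the center of the ring of differential operators on a smooth variety over $\Z/p^n\Z$. \emph{Compos. Math.}, 149:63--80, 2013.

\bibitem[Tan1]{Tan1} T.~Tanisaki. The Beilinson--Bernstein correspondence for quantized enveloping algebras. \emph{Math. Z.}, 250:299--361, 2005.

\bibitem[Tan2]{Tan2} T.~Tanisaki. Differential operators on quantized flag manifolds at roots of unity III. arXiv:2006.11491.

\end{thebibliography}

\end{document}
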